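\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}

\title{The Asymptotic Value of the Burnt Pancake Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of prefix reversals needed to sort a signed permutation, or equivalently the number of flips needed to sort a stack of burnt pancakes. Our main result is that the worst stack of $n$ burnt pancakes needs $(3/2+o(1))n$ flips. The leading constant was known to lie between $3/2$ and $2$, a gap that goes back to Gates and Papadimitriou. As a consequence, the upper bound for ordinary pancakes drops from $18n/11+O(1)$ to $(3/2+o(1))n$. We also prove the conjecture of Cibulka that a random burnt stack needs $n+\Theta(n/\log n)$ flips on average. As in the correspondence between reversals and cross-caps used by Fuladi, Hubard and de Mesmay, everything depends on the order of the moves. We find a suitable order by an entropy argument, and then reduce the worst case to the random one.
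\end{abstract}

\section{Introduction}

\subparagraph*{Prefix reversals and pancake numbers.}
A \emph{flip} takes some pancakes from the top of a stack and turns them over as a whole. The pancake problem~\cite{Dweighter} asks for the least number $f(n)$ of flips that suffices to sort any stack of $n$ pancakes by size. Gates and Papadimitriou~\cite{GP} proved that $f(n)\leq(5n+5)/3$. To our knowledge, the best bounds are $15n/14-O(1)$ from below, due to Heydari and Sudborough~\cite{HS}, and $18n/11+O(1)$ from above, due to Chitturi et al.~\cite{Chitturi}.

Gates and Papadimitriou also introduced a variant in which each pancake has a burnt side that must end up facing down. This is the problem of sorting a signed permutation by prefix reversals. We write $g(n)$ for the number of flips needed by the worst stack of $n$ burnt pancakes. They obtained bounds with leading constants $3/2$ and $2$, and Cohen and Blum~\cite{CB} showed that $3n/2\leq g(n)\leq 2n-2$ for $n\geq10$. As far as we know, only the additive constants have been improved since. The sorted stack with every pancake upside down, once believed to be the worst, needs $3n/2+O(1)$ flips~\cite{HS}, but Cibulka~\cite{Cibulka} found that it is not always the worst. In contrast, for unrestricted signed reversals Hannenhalli and Pevzner~\cite{HP} gave an exact formula for the distance.

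The situation for random stacks is similar. Let $\bar g(n)$ be the mean, over all $2^nn!$ burnt stacks, of the least number of flips that sorts the stack. Cibulka~\cite{Cibulka} proved that $n+\Omega(n/\log n)\leq\bar g(n)\leq 7n/4+O(1)$, and proposed that the lower bound is the truth.

\begin{conjecture}[Cibulka]\label{conj}
We have $\bar g(n)=n+\Theta(n/\log n)$.
\end{conjecture}

\subparagraph*{Our results.}
We first settle the average case.

\begin{theorem}\label{T:average}
We have $\bar g(n)\leq n+O(n/\log n)$. Hence Conjecture~\ref{conj} holds.
\end{theorem}

Our main result determines the leading constant in the worst case.

\begin{theorem}\label{T:main}
We have $g(n)=(3/2+o(1))n$.
\end{theorem}

Ignoring the burnt sides gives the following.

\begin{corollary}
We have $f(n)\leq(3/2+o(1))n$, and a random stack of $n$ ordinary pancakes needs at most $n+O(n/\log n)$ flips on average.
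\end{corollary}

The second bound improves on the $17n/12+O(1)$ of~\cite{Cibulka}. Our proofs show that short sequences of flips exist, but they do not give an efficient way of finding them. The leading constant of $f(n)$ remains open.

\subparagraph*{Main ideas and proof techniques.}
Fuladi, Hubard and de Mesmay~\cite{FHM} (see also~\cite{FHM2}) read a signed reversal as a cross-cap in a drawing of a graph. Removing a one-sided loop flips a wedge around the vertex, and this changes which of the other loops are one-sided. Their key idea is to choose the \emph{order} of the removals so that the supply of one-sided loops does not run out, which they do with a greedy rule from the theory of Hannenhalli and Pevzner. They then connect all the cross-caps to one base point. Pancake sorting is an extreme case of this picture. If we trace the pancakes through a sequence of flips, every cross-cap lies on the face that runs along the top of the stack, so no connecting paths are needed.

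The order of the moves also matters here, although we use no theorem of~\cite{FHM}. In our setting, a flip that creates a correct adjacency dictates the next such flip, which is possible only if a certain sign is right. So there is no choice left for a greedy rule. We restore some choice by cutting the sequence of desired flips into chunks of logarithmic length, and we look for an order of the chunks in which all the signs come out right. An entropy computation shows that such an order exists for a fraction $\exp(-n^{0.9})$ of the instances. By concentration of measure, almost every instance is close to one of these. The entropy computation is in the spirit of Radhakrishnan~\cite{Rad}, and boosting a very small probability by concentration is a device of Frieze~\cite{Frieze}.

An arbitrary stack need not look random, so we route it through intermediate configurations that do. Creating a correct adjacency may break an old one, which leaves one side of a pancake without a partner. We pair up these sides by temporary adjacencies. Since each temporary adjacency serves two sides, $n/2$ of them are enough, and this is the source of the constant $3/2$. We choose them so as to avoid short cycles, and then the result on random stacks lets us pay $1+o(1)$ flips for each adjacency created. This procedure can get stuck on small self-contained pieces, which we treat by processing many equal pieces together, each with a suitable delay.

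Two further ingredients are borrowed. The alternating cycles below are those of the breakpoint graph of Bafna and Pevzner~\cite{BP}, and allowing closed rings in intermediate configurations comes from the double cut and join model~\cite{YAF}.

\subparagraph*{Outline.}
Section~\ref{S:pre} contains the definitions and three basic lemmas. Theorem~\ref{T:average} is proved in Section~\ref{S:average} and Theorem~\ref{T:main} in Section~\ref{S:main}.

\section{Preliminaries}\label{S:pre}

\subparagraph*{Stacks.}
All pancakes are burnt from now on. A \emph{pancake} is a pair of distinguishable \emph{sides}. A \emph{stack} is an ordering of the pancakes together with a choice of the upper side of each. Two sides that touch form an \emph{adjacency}, and $A(S)$ is the set of adjacencies of the stack $S$. A flip at an adjacency breaks it, attaches the former top side of the stack to its lower side, and brings its upper side to the top. It preserves every other adjacency. Turning over the entire stack also counts as a flip.

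The least number of flips that transforms $S$ into $T$ is a metric $d(S,T)$. Deleting the same pancakes from $S$ and $T$ does not increase it.

\begin{lemma}\label{L:blocks}
For any two stacks on the same pancakes, $d(S,T)\leq 3\,(|A(T)\setminus A(S)|+1)$.
\end{lemma}

\begin{proof}
Cut $T$ at the adjacencies missing from $S$. Each resulting block is contiguous in $S$. We put the blocks in place starting from the bottom. One flip brings a block to the top, at most one orients it, and one moves it to its position.
\end{proof}

\subparagraph*{Matchings, strips and rings.}
A \emph{matching} is a set of disjoint pairs of sides, which we call edges. An unmatched side is \emph{free}. Let $P$ be the set of edges that join the two sides of each pancake. We regard these as distinct from the edges of all other matchings, so parallel edges may occur and form cycles of length two. The components of the graph $P\cup M$ are paths and cycles, called the \emph{strips} and the \emph{rings} of $M$.

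A stack \emph{represents} a perfect matching $M$ if it is obtained by opening each ring at one edge of $M$ and piling up the resulting strips, in any order and directions. We set $\delta(S,M)=|M\setminus A(S)|$. For perfect matchings $M$ and $M'$, let $c(M,M')$ be the least number such that every stack representing $M$ is within that distance of some stack representing $M'$. The function $c$ satisfies the triangle inequality.

\begin{lemma}\label{L:rings}
Let $M$ and $M'$ be perfect matchings.
\begin{itemize}
\item[(i)] If $T$ represents $M$, then $d(S,T)\leq6\,\delta(S,M)$ for every stack $S$.
\item[(ii)] We have $c(M,M')\leq15\,|M'\setminus M|$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\rho$ be the number of rings. Each ring has an edge of $M$ outside $A(S)$, so $\rho\leq\delta(S,M)$. Since $|A(T)\setminus A(S)|\leq\delta(S,M)+\rho-1$, Lemma~\ref{L:blocks} applies.

(ii) Let $w=|M'\setminus M|\geq1$. The two matchings have the same rings, except for at most $w$ rings of each. From a stack representing $M$, remove the exceptional rings of $M$, then open those of $M'$ and put them on top. A new adjacency closes a gap left by a removed ring, or lies in $M'\setminus M$, or is an edge at which a removed ring had been opened, or lies directly below one of the new strips. There are at most $w$ of each kind, and $3(4w+1)\leq15w$.
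\end{proof}

\subparagraph*{Random matchings.}
There are $(2m-1)!!\leq2^mm!$ perfect matchings on $2m$ points. The union of a fixed one and a uniformly random one has $\sum_{i=1}^m1/(2i-1)=O(\log m)$ cycles in expectation. A \emph{switch} replaces two edges of a matching by two other edges on the same four points. The next lemma is a standard consequence of Azuma's inequality, see~\cite[Theorem~2.19]{Wormald}. Its last sentence follows directly from the tail bound.

\begin{lemma}\label{L:concentration}
Let $\Phi$ be a function of a uniformly random perfect matching on $2m$ points that changes by at most a constant $C$ under a switch. Then
\[\Pr(|\Phi-\E\Phi|\geq\lambda)\leq2\exp\left(-\lambda^2/(2C^2m)\right).\]
In particular, if $\Pr(\Phi\leq a)\geq\exp(-m^{0.9})/(2m)$, then $\E\Phi\leq a+O(m^{0.95})$.
\end{lemma}

\section{Proving the conjecture of Cibulka}\label{S:average}

We isolate the question of ordering the flips as a game. A \emph{signed order} is a pile of cards numbered $1,\dots,m$, each carrying a sign. A positive card can be \emph{played}: this reverses the order and the signs of the cards above it, and removes it. This is our analogue of the one-sided loop move of~\cite{FHM}.

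For large $m$, let $t=3\lfloor(\log_2m)/30\rfloor$ and $q=\lfloor m/t\rfloor$, so that $2^t\leq m^{0.1}$. We divide the cards $1,\dots,qt$ into $q$ \emph{chunks} of $t$ consecutive numbers. A chunk is \emph{playable} if its cards can be played one after the other in increasing order of their numbers. For each relative order of its cards in the pile, exactly one choice of their signs makes it playable. A signed order is \emph{good} if all the chunks can be played one after the other, in some order.

\begin{lemma}\label{L:play}
Let $a_1b_1,\dots,a_mb_m$ be distinct adjacencies of a stack $S$. Order their indices as they appear in $S$, and call $i$ positive if $b_i$ is above $a_i$. If this signed order is good, then there is a stack $S'$ with $d(S,S')\leq m$ such that $A(S')$ contains all the other adjacencies of $S$, and all but $O(m/\log m)$ of the pairs $b_ia_{i+1}$.
\end{lemma}

\begin{proof}
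When card $i$ is played, we flip at $a_ib_i$. This changes the order and the signs of the remaining adjacencies as in the game. It attaches the top side to $a_i$ and brings $b_i$ to the top. Therefore $b_ia_{i+1}$ is created whenever $i$ and $i+1$ lie in the same chunk, and it is never broken afterwards. At most $q+t$ pairs are missed.
\end{proof}

To count the good orders, we need to know that random moves randomize the signs. For $u\in[0,1]$, the \emph{flip at $u$} is the map of $[0,1]$ that sends $x$ to $u-x$ if $x<u$ and fixes it otherwise. In the first case we say that $x$ is \emph{turned}. This map preserves the Lebesgue measure.

\begin{lemma}\label{L:parity}
Let $x_1,\dots,x_t,u_1,\dots,u_s$ be independent and uniform in $[0,1]$, where $s$ is a multiple of $3$. Apply the flips at $u_1,\dots,u_s$ in this order to the points $x=(x_1,\dots,x_t)$. Let $y$ be their final positions, and let $\pi\in\mathbb Z_2^t$ record how often each point was turned. Then for every measurable $h\colon[0,1]^{2t}\to\mathbb Z_2^t$ and every $0<\eta<1/4$,
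\[\Pr\big(\pi=h(x,y)\big)\leq2^{-t}+16t^2\eta+t\exp(-\eta^3s/3).\]
\end{lemma}

\begin{proof}
We may assume that $s>0$. Group the flips into consecutive triples. A point is \emph{isolated} for a triple if, just before that triple, it is at distance more than $4\eta$ from the other $t-1$ points and from $1$. For an isolated point at position $\xi$, consider the triples of the two forms
\[(\xi+p,\;w,\;p+z)\qquad\text{and}\qquad(\xi+p,\;p+w,\;w+z),\]
where $p,z\in(\eta,2\eta)$ and $w\in(0,\eta)$. We call them the \emph{toggles} of this point.

The first flip of a toggle sends the point to $p$ and leaves all the other points beyond $4\eta$, where the next two flips do not reach them. With the first form, the point then stays at $p$ and moves to $z$. With the second form, it moves to $w$ and then to $z$. So the two forms give the same positions to all the points, and they differ in the parity of this point only. They are two disjoint sets of volume $\eta^3$, and exchanging them for fixed $(p,w,z)$ preserves volume. No triple is a toggle of two points.

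Let $\mathcal E$ be the event that every point has a toggle among the $s/3$ triples. On $\mathcal E$, changing the form of the first toggle of the $i$th point is a measure-preserving involution. It fixes $x$ and $y$, and it changes exactly the $i$th coordinate of $\pi$. Hence $\pi-h(x,y)$ is uniform on $\mathcal E$, and $\Pr(\mathcal E\text{ and }\pi=h(x,y))\leq2^{-t}$.

At any time the $t$ points are independent and uniform. So a given point fails to be isolated for a given triple with probability at most $8t\eta$. By Markov's inequality, it fails for more than half of the triples with probability at most $16t\eta$. Whenever it is isolated, the next triple is one of its toggles with conditional probability $2\eta^3$. Thus the probability that it is isolated at least $s/6$ times and has no toggle is at most $(1-2\eta^3)^{s/6}$. A union bound over the points finishes the proof.
\end{proof}

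\begin{lemma}\label{L:count}
For large $m$, the fraction of signed orders that are good is at least $\exp(-m^{0.9})$.
\end{lemma}

\begin{proof}
The cards outside the chunks have no influence, so we only consider the $m'=qt$ others. Choose a uniformly random order $\omega$ of the chunks, and give the cards independent uniform depths in $[0,1]$. Play the chunks in the order $\omega$ regardless of signs, where playing a card at depth $u$ applies the flip at $u$ to the depths of the remaining cards. Then give each card the initial sign that makes it positive when it is played. This defines a random good signed order $\sigma$.

Given $\omega$, the order $\sigma$ is uniform on a set of size $m'!$. Its entropy is therefore
\begin{equation}\label{E:entropy}
H(\sigma)=\log m'!+\log q!-H(\omega\mid\sigma).
\end{equation}
Let $X_k$ be the number of playable chunks when $k$ chunks remain. The order $\sigma$ and the chunks played so far determine the current pile, and the next chunk is a playable one. By the chain rule and Jensen's inequality,
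\[H(\omega\mid\sigma)\leq\sum_{k=1}^q\E\log X_k\leq\sum_{k=1}^q\log\E X_k .\]

To bound $\E X_k$, fix $\omega$ and consider the chunk that will be played after $j$ further chunks, where $0\leq j<k$. Flips preserve the measure. Hence the current depths $x$ of its cards and the depths of the next $jt$ moves are independent and uniform. After these moves the chunk is playable, so its signs at that time are determined by its depths $y$ at that time. The signs that would make it playable now are determined by $x$. Thus it is playable now exactly when the parities of its cards over these $jt$ moves equal a certain function of $x$ and $y$. We apply Lemma~\ref{L:parity} with $\eta=m^{-1/4}$ and sum over $j$ to get
\[\E X_k\leq k2^{-t}+Y,\qquad\text{where }Y=16tm\eta+t+3\eta^{-3}=O(m^{3/4}\log m).\]
Consequently,
\[H(\omega\mid\sigma)\leq\log q!-m'\log2+\sum_{k=1}^q\frac{2^tY}{k}\leq\log q!-m'\log2+O(m^{0.85}\log^2m).\]
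With~\eqref{E:entropy}, this gives $H(\sigma)\geq\log(2^{m'}m'!)-m^{0.9}$. The number of good orders is at least $\exp H(\sigma)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:average}]
Let $S$ be the sorted stack. For a perfect matching $M$ of its $2n$ sides, define
\[\Phi(M)=\min_{S'}\big(d(S,S')+6\,\delta(S',M)\big).\]
A switch changes $\Phi$ by at most $12$.

Each signed order of $n-1$ cards names the adjacencies of $S$ as $a_ib_i$, as in Lemma~\ref{L:play}. Let $b_0$ be the top side and $a_n$ the bottom side of $S$, and associate to the signed order the matching $\{b_ia_{i+1}:0\leq i<n\}$. This map is injective, since the names can be recovered by walking from $b_0$. By Lemma~\ref{L:play}, good orders give matchings with $\Phi\leq n+O(n/\log n)$. By Lemma~\ref{L:count}, these form a fraction at least $\exp(-n^{0.9})/(2n)$ of all perfect matchings. Lemma~\ref{L:concentration} now shows that $\Phi\leq n+O(n/\log n)$ for all but a fraction $\exp(-\Omega(n^{0.9}))$ of them.

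Let $T$ be a uniformly random stack, and let $M$ consist of $A(T)$ and the edge joining the top and bottom sides of $T$. Then $M$ is uniform among the $2^{n-1}(n-1)!$ matchings with a single ring, which form a fraction at least $1/(2n)$ of all perfect matchings. Moreover $T$ represents $M$, so $d(S,T)\leq\Phi(M)$ by Lemma~\ref{L:rings}(i). Thus $d(S,T)\leq n+O(n/\log n)$ except with probability $\exp(-\Omega(n^{0.9}))$. Since $d(S,T)\leq3n$ always holds, the bound on the mean follows.
\end{proof}

\section{The Burnt Pancake Number}\label{S:main}

In this section we prove Theorem~\ref{T:main}, that $g(n)=(3/2+o(1))n$. In Section~\ref{S:exchange} we adapt the previous argument to a local modification of a matching. In Section~\ref{S:plans} we use it to turn any plan without short cycles into flips. We construct such plans first for many copies of a fixed stack, in Section~\ref{S:copies}, and then for the general case, in Section~\ref{S:general}.

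\subsection{Exchanges in a Random Environment}\label{S:exchange}

An \emph{exchange} replaces edges $a_1b_1,\dots,a_Wb_W$ of a matching by $b_1a_2,\dots,b_{W-1}a_W,b_Wa_1$.

\begin{lemma}\label{L:exchange}
Let $M'$ be obtained from a matching $M$ by an exchange of $W$ edges that lie in $W$ distinct strips of $M$. Let $N$ be a uniformly random perfect matching of the free sides of $M$. Then
\[\E\,c(M\cup N,M'\cup N)\leq W+O(W/\log W),\]
where the implied constant is absolute.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:rings}(ii), we may assume that $W$ is large. Suppose first that there are only $2W$ pancakes, two in each of these strips. Define
\[\Phi(N)=\min_{S,S'}\big(6\,\delta(S,M\cup N)+d(S,S')+6\,\delta(S',M'\cup N)\big).\]
Then $c(M\cup N,M'\cup N)\leq\Phi(N)$ by Lemma~\ref{L:rings}(i), and a switch changes $\Phi$ by at most $24$. Given a good signed order of $W$ cards, pile up the strips accordingly into a stack $S$, and let $N$ be the matching that links them in this order into one ring. Lemma~\ref{L:play} gives $\Phi(N)\leq W+O(W/\log W)$. Each $N$ arises from at most $2W$ signed orders. So Lemmas~\ref{L:count} and~\ref{L:concentration} give the desired bound on $\E\Phi$.

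In the general case, start at one of the $2W$ ends of our strips, and follow edges of $N$ and other strips until another of these ends is reached. This defines a perfect matching on the $2W$ ends. It is uniform, because the law of $N$ is invariant under permutations of these ends.

Cut each of our strips in two at its exchanged edge, and add the strips along each connecting path to one of the two halves that it connects. We get $2W$ blocks, which together cover the $\rho$ rings of $M\cup N$ that meet the exchange. Treating the blocks as pancakes puts us in the first case. From any stack representing $M\cup N$, we can move these rings to the top and open them between blocks with $O(\rho)$ flips, by Lemma~\ref{L:blocks}. The flips of the first case then leave the other rings untouched. As $\E\rho=O(\log W)$, the lemma follows.
\end{proof}

\subsection{From Plans to Flips}\label{S:plans}

A \emph{plan} with $R$ rounds is a sequence of matchings $F_0,\dots,F_R$ of the following kind. There is a fixed matching $B$, and in round $r$ we choose a set $J_r\subseteq B\setminus F_{r-1}$ of edges, called \emph{joins}. The matching $F_r$ consists of $J_r$ and the edges of $F_{r-1}$ that share no side with $J_r$. A side is \emph{freed} in round $r$ if it is matched in $F_{r-1}$ and free in $F_r$. The plan has \emph{girth greater than $\gamma$} if, for every $r$, the graph $P\cup F_{r-1}\cup J_r$ has no cycle of length at most $\gamma$.

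The next lemma says that a join costs one flip and a freed side costs half a flip. It is important that $\gamma$ does not depend on $R$.

\begin{lemma}\label{L:plan}
For every $\varepsilon>0$ there is an integer $\gamma\geq2$ such that the following holds for every $R$ and every $n\geq n_0(\varepsilon,R)$. Consider a plan on $n$ pancakes with at most $R$ rounds and girth greater than $\gamma$, which makes $j$ joins and frees $\varphi$ sides. Let $F_0$ and $F$ be its first and last matchings. Then for any stacks $S$ and $S'$,
\[d(S,S')\leq j+\frac\varphi2+\varepsilon n+6\big(n-|F_0\cap A(S)|\big)+6\big(n-|F\cap A(S')|\big).\]
\end{lemma}

\begin{proof}
It is enough to prove the bound with $O(\varepsilon n)$ in place of $\varepsilon n$, for an absolute implied constant and $\varepsilon<1$. Choose $W$ with $1/\log W\leq\varepsilon$, then $D$ with $W(1-\varepsilon)^D\leq\varepsilon$, and then $\gamma\geq\max(2D+2W,W/\varepsilon)$. By adding empty rounds we may assume that there are exactly $R$ rounds. In this proof, \emph{bounded} means bounded in terms of $\varepsilon$ and $R$.

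\textbf{Completing the matchings.}
A join is never removed, since all joins belong to $B$. Hence the indices $r$ for which a given side is free in $F_r$ form an interval. We put two sides in the same class if they have the same nonempty interval.

Start with the graph $P\cup F_0\cup J_1\cup\dots\cup J_R$. As long as some class contains two sides that have no temporary edge and are at distance more than $\gamma$ in the current graph, we connect them by a \emph{temporary} edge. All degrees stay at most $4$, so only a bounded number of sides are left over. No temporary edge lies on a cycle of length at most $\gamma$, as one sees by considering the last one added to such a cycle.

Let $M_r$ consist of $F_r$, the temporary edges between sides that are free in $F_r$, and an arbitrary pairing of the remaining sides. We call the edges of the last kind \emph{irregular}. Their number is bounded. Each $M_r$ is a perfect matching, and every cycle of length at most $\gamma$ in $\Gamma_r=P\cup M_{r-1}\cup M_r$ contains an irregular edge. A temporary edge that first appears in $M_r$, with $r\geq1$, covers two sides freed in round $r$. Therefore
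\begin{equation}\label{E:total}
\sum_{r=1}^R|M_r\setminus M_{r-1}|\leq j+\varphi/2+o(n)\leq2n+o(n).
\end{equation}

\textbf{Dividing a round into exchanges.}
The symmetric difference of $M_{r-1}$ and $M_r$ is a union of alternating cycles, which we treat one at a time. Write such a cycle as $a_1b_1\dots a_hb_h$, with $a_ib_i\in M_{r-1}$. For $i=0,W,2W,\dots$, as long as $i+W\leq h$, we exchange the edges $a_{i+1}b_{i+1},\dots,a_{i+W}b_{i+W}$. If $i>0$, we then switch the two edges $b_ia_1$ and $b_{i+W}a_{i+1}$ to $b_ia_{i+1}$ and $b_{i+W}a_1$. At the end, at most $W$ edges remain to be changed, and we change them all at once.

Just before an exchange, the current matching $M$ is contained in $M_{r-1}\cup M_r$, except possibly for the edge $b_ia_1$ when $i>0$. Call the $2W$ sides of the exchange its \emph{terminals}. Call the exchange \emph{regular} if no irregular edge is within distance $\gamma$ of a terminal in $\Gamma_r$. Since $\Gamma_r$ has maximum degree $3$, only a bounded number of exchanges are not regular.

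Start at a terminal of a regular exchange, and walk through its pancake and onwards along its ring in $M$. We claim that the walk passes through at least $D$ pancakes by the time it reaches another terminal. Otherwise it is a path $Q$ of length less than $2D$ between two terminals. Let $\Pi$ be the path $a_{i+1}b_{i+1}\dots a_{i+W}b_{i+W}$ in $\Gamma_r$, preceded by $b_i$ if $i>0$. The paths $Q$ and $\Pi$ share no edge. If $Q$ uses $b_ia_1$, replace $Q$ by its part between $b_i$ and a terminal that avoids this edge. In either case, $Q$ is now a path in $\Gamma_r$ between two distinct vertices of $\Pi$. Then $Q\cup\Pi$ contains a cycle of length at most $2D+2W\leq\gamma$ with no irregular edge, a contradiction.

\textbf{Creating a random environment.}
The sequence of matchings constructed so far is deterministic. We now mark each pancake independently with probability $\varepsilon$, and split every marked pancake into two pancakes, each with one old side and one new side. Let $N$ be a uniformly random perfect matching of the new sides. We add this same $N$ to every matching of our sequence, and bound the expected value of $c$ for each step.

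Consider a regular exchange. By the claim, with probability at least $1-2W(1-\varepsilon)^D\geq1-2\varepsilon$, each of its $2W$ walks meets a marked pancake. In that case the exchanged edges lie in distinct strips of $M$ after the splitting, and Lemma~\ref{L:exchange} applies conditionally on the marking. Otherwise we use Lemma~\ref{L:rings}(ii). The expected cost of the exchange and of the switch that follows it is thus at most $(1+O(\varepsilon))W$.

The last step on each alternating cycle costs at most $15W$. If the cycle has no irregular edge, then $2h>\gamma$, and this cost is $O(\varepsilon h)$. The exchanges that are not regular and the last steps of the other cycles have bounded total cost. By~\eqref{E:total} and the triangle inequality,
\[\E\,c(M_0\cup N,M_R\cup N)\leq j+\varphi/2+O(\varepsilon n).\]

Finally, split the marked pancakes in place in $S$ and in $S'$. This does not decrease their distance. If $\mu$ pancakes are marked, then the split stacks satisfy
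\[\delta(S,M_0\cup N)\leq\mu+n-|F_0\cap A(S)|,\qquad\delta(S',M_R\cup N)\leq\mu+n-|F\cap A(S')|.\]
We apply Lemma~\ref{L:rings}(i) at both ends and take expectations. Since $\E\mu=\varepsilon n$, this proves the lemma.
\end{proof}

\subsection{Many Copies of a Fixed Stack}\label{S:copies}

Two stacks $\alpha$ and $\beta$ on the same pancakes form a \emph{framed pair} if they have the same top side and the same bottom side. We write $\alpha^k$ for a pile of $k$ disjoint copies of $\alpha$, and $\beta^k$ for the result of rearranging each of them into $\beta$.

\begin{lemma}\label{L:copies}
Fix a framed pair $(\alpha,\beta)$ and let $b=|A(\beta)\setminus A(\alpha)|$. Then $d(\alpha^k,\beta^k)\leq\frac32bk+o(k)$.
\end{lemma}

\begin{proof}
We use induction on $b$. If $b=0$, then $\alpha=\beta$. Otherwise, let $x$ be the bottom side of the longest common prefix of $\alpha$ and $\beta$, and let $xy$ be the adjacency of $\beta$ at $x$. In $\alpha$, the sides $x$ and $y$ lie in distinct adjacencies $xx'$ and $yy'$, and the first is above the second.

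\textbf{Opening a copy.}
Suppose that a copy of $\alpha$ appears, the right way up, inside a larger stack. If $y$ faces up, we flip at $xx'$ and then at $yy'$. If $y$ faces down, we flip at $yy'$ and then at $xx'$. In both cases, these two flips break $xx'$ and $yy'$, create $xy$, and do not move anything below the copy. One of $x'$ and $y'$, which we call $z^-$, gets attached to the former top side of the large stack. The other one, $z^+$, becomes the new top side.

\textbf{Closing a copy.}
Consider an opened copy on its own, with the matching $(A(\alpha)\setminus\{xx',yy'\})\cup\{xy\}$, which has no ring. As long as there are at least two strips, some edge of $A(\beta)$ connects two different strips. We add such an edge and remove the edges that share a side with it. This creates no ring and removes no edge of $A(\beta)$, so the process ends with a single strip. The top and bottom sides of $\alpha$ remain free throughout. Hence this strip is a stack $\alpha'$ that forms a framed pair with $\beta$.

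Number these steps from $1$ to $j$, the opening being step $1$. Then $|A(\beta)\setminus A(\alpha')|=b-j$. Since $\alpha$ and $\alpha'$ have equally many adjacencies, exactly $j$ edges were removed, and each removal freed one side. Two sides were freed by the opening, so steps $2,\dots,j$ free $j-2$ sides. Let $r^+$ and $r^-$ be the steps at which $z^+$ and $z^-$ are matched again.

By the induction hypothesis, it is enough to show that $d(\alpha^k,\alpha'^k)\leq\frac32jk+o(k)$. Fix $\varepsilon>0$, let $\gamma$ be given by Lemma~\ref{L:plan}, and let $K=\lceil1/\varepsilon\rceil$. Implied constants in the rest of this proof may depend on $\alpha$, but not on $\varepsilon$.

\textbf{Opening the copies in chains.}
We maintain a graph $\Lambda$ on the $k$ copies, which is initially the path given by their order in $\alpha^k$. As long as possible, we choose $2K$ unopened copies whose pairwise distances in $\Lambda$ exceed $\gamma$. Unopened copies are still contiguous in the current stack. After turning the whole stack over if necessary, at least $K$ of the chosen copies are the right way up. We open $K$ of these, from top to bottom, and call them a \emph{chain}. This creates an adjacency, called a \emph{link}, between $z^+$ in the $i$th copy of the chain and $z^-$ in the $(i+1)$st, for $1\leq i<K$. We add the links to $\Lambda$.

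The graph $\Lambda$ has maximum degree at most $4$, so the number of copies that remain unopened is bounded independently of $k$. Moreover, $\Lambda$ has no cycle of length at most $\gamma$. Indeed, any cycle contains a link. Consider the last chain that contributes one. Its links form a path, so the cycle also connects two distinct copies of this chain by older edges, and more than $\gamma$ of these are needed.

This phase uses at most $2k+\varepsilon k$ flips. Let $S$ be the resulting stack. Let $F_0$ be $A(S)$ without the adjacency at $z^-$ in the first copy of each chain. Then $F_0$ omits at most $\varepsilon k$ adjacencies of $S$, and its edges between different copies correspond exactly to the edges of $\Lambda$.

\textbf{Closing the copies with delays.}
We define a plan starting from $F_0$. In each chain, the $i$th copy performs step $r$, for $2\leq r\leq j$, in round
\[r+i(r^+-r^-)+Kj .\]
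There are at most $(2K+1)j$ rounds. The delays are chosen so that $z^+$ in the $i$th copy and $z^-$ in the $(i+1)$st are joined in the same round. Thus removing a link frees no side. The plan makes at most $(j-1)k$ joins and frees at most $(j-2)k$ sides.

The plan has girth greater than $\gamma$. In each round, a copy has no ring and receives at most one join, which connects two of its strips. So no cycle stays within one copy. A cycle that visits several copies yields a closed trail in $\Lambda$, and hence has more than $\gamma$ edges.

The last matching of the plan is $A(\alpha'^k)$, except inside the unopened copies. For large $k$, Lemma~\ref{L:plan} therefore gives
\[d(\alpha^k,\alpha'^k)\leq2k+(j-1)k+\frac{(j-2)k}{2}+O(\varepsilon k)=\frac32jk+O(\varepsilon k).\]
As $\varepsilon$ was arbitrary, this completes the induction.
\end{proof}

\subsection{Arbitrary Stacks}\label{S:general}

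Let $S$ and $T$ be stacks on $n$ pancakes, and let $B=A(T)$. Fix $0<\varepsilon<1$, let $\gamma$ be given by Lemma~\ref{L:plan}, and let $L=\lceil\gamma/\varepsilon\rceil$. For a matching $F$, we call an edge of $B\setminus F$ \emph{long} if its sides are at distance at least $\gamma$ in $P\cup F$. Sides in different components are at infinite distance. We reduce the problem to Lemma~\ref{L:copies} as follows.

\begin{framed}
\noindent\textbf{The reduction.} Start with $F=A(S)$.
\begin{itemize}
\item \textbf{Step 1: While there are at least $\varepsilon n$ long edges.} Choose a maximal set of long edges that are pairwise at distance at least $\gamma$ in $P\cup F$. Perform them as one round of joins.
\item \textbf{Step 2: Cut into pieces.} Open each ring of $F$ that has at most $L$ pancakes. Cut each larger component into as few strips of at most $L$ pancakes as possible. Call all the strips now present \emph{pieces}, and pile them up into a stack $S'$.
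\item \textbf{Step 3: Sort the pieces.} Rearrange each piece into a pile of the maximal runs of $T$ that consist of its pancakes. Call the resulting stack $T'$.
\end{itemize}
\end{framed}

\subparagraph*{The proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The lower bound $g(n)\geq3n/2$ for $n\geq10$ is in~\cite{CB}. For the upper bound, we estimate $d(S,S')$, $d(T',T)$ and $d(S',T')$ for large $n$. All the implied constants below are absolute.

\textbf{From $S$ to $S'$.}
The graph $P\cup F$ has maximum degree $2$, so at most $4\gamma$ long edges are at distance less than $\gamma$ from a given one. Each round of Step~1 therefore has at least $\varepsilon n/(4\gamma)$ joins, and there are at most $4\gamma/\varepsilon$ rounds. These rounds form a plan of girth greater than $\gamma$. Indeed, a cycle with exactly one join of the current round is longer than $\gamma$ because that join is long. A cycle with several is longer than $\gamma$ because they are far apart. A cycle with none cannot exist in the first round, and in a later round it was already present in the previous one.

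When Step~1 stops, $P\cup F$ has at most $2\varepsilon n$ components. To see this, note that if there are several components, then each of them is left by an edge of $B$, and such an edge is long. Let $j$ be the number of joins. The final matching has at least $n-2\varepsilon n$ edges, so at most $j+2\varepsilon n$ edges were removed. Each of them freed at most one side.

Step~2 deletes at most $2n/L$ edges from the components with more than $L$ pancakes. So it deletes $O(\varepsilon n)$ edges in all, and there are $O(\varepsilon n)$ pieces. By Lemma~\ref{L:plan},
\[d(S,S')\leq\tfrac32j+O(\varepsilon n).\]

\textbf{From $T'$ to $T$.}
Consider an edge of $B$ between two different pieces. Either it is long, or its sides are connected by a path of length less than $\gamma$ through one of the edges deleted from the large components. There are at most $\varepsilon n+4\gamma n/L=O(\varepsilon n)$ such edges. Every other edge of $B$ is an adjacency of $T'$. Hence $d(T',T)=O(\varepsilon n)$ by Lemma~\ref{L:blocks}.

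\textbf{From $S'$ to $T'$.}
Add a dummy pancake above and below each piece, in both stacks. This does not decrease their distance, and it turns each piece into a framed pair $(\alpha,\beta)$ on at most $L+2$ pancakes. Every join that was not deleted in Step~2 is an adjacency of both $\alpha$ and $\beta$ for its piece. The sum of $|A(\beta)\setminus A(\alpha)|$ over all the pieces is therefore at most $n-j+O(\varepsilon n)$.

Up to renaming the pancakes, the number of types of these framed pairs is bounded in terms of $L$. By Lemma~\ref{L:blocks}, we can group the pieces by type, and restore their order at the end, with $O(\varepsilon n)$ flips. We bring each group in turn to the top with $O(1)$ flips and apply Lemma~\ref{L:copies} to it. The error terms add up to $o(n)$, so
\[d(S',T')\leq\tfrac32(n-j)+O(\varepsilon n).\]

Adding the three estimates gives $d(S,T)\leq\frac32n+O(\varepsilon n)$ for all $S$ and $T$, once $n$ is large enough in terms of $\varepsilon$. Since $\varepsilon$ was arbitrary, the theorem follows.
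\end{proof}

\end{document}
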